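\documentclass[10pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.1in]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\FB}{\mathfrak{F}}
\newcommand{\Pp}{\mathscr{P}^{+}}
\newcommand{\Pm}{\mathscr{P}^{-}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Hm}{\mathscr{H}^{n-1}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Free boundary regularity without flatness\\ for fully nonlinear one-phase problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study Perron solutions of one-phase problems driven by fully nonlinear, possibly doubly degenerate, elliptic operators. We assume neither flatness of the free boundary nor concavity of the operator. In the plane we prove that Caffarelli's minimal solutions are classical, which Jerison and Kamburov conjectured for the Laplacian. We also prove that the free boundary of a planar least supersolution consists locally of at most two $C^{1,\beta}$ curves. Both statements fail in dimension three, where we construct a singular cone for a Bellman operator. In every dimension, for almost every member of a monotone family of data, we show that the free boundary has finite $\Hm$-measure and is $C^{1,\beta}$ outside a closed set of dimension at most $n-1-\varepsilon$.
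\end{abstract}

\noindent{\bf Keywords}: one-phase problems, Perron solutions, fully nonlinear operators, singular set.

\noindent{\bf MSC2020}: 35R35, 35J60, 35J70, 35B65.

\section{Introduction}

This paper concerns non-negative solutions of
\begin{equation}\label{P}
\left\{\begin{array}{rcll}
\G[u]:=\mathcal H(x,\nabla u)F(x,D^2u)&=&f(x)&\text{in }\Omega^+(u):=\{u>0\},\\
|\nabla u|&=&Q(x)&\text{on }\FB(u):=\partial\Omega^+(u)\cap\Omega,
\end{array}\right.
\end{equation}
where $\Omega\subset\R^n$, $n\ge2$, and $F$ is uniformly elliptic. The factor $\mathcal H$ is either $1$ or comparable to $|\xi|^p+\mathfrak a(x)|\xi|^q$. Da Silva, Rampasso, Ricarte and Vivas \cite{SRRV} proved that $\FB(u)$ is $C^{1,\beta}$ wherever it is flat or Lipschitz. We address the question that such a theorem leaves open: for the solutions that can actually be constructed, at which points does its hypothesis hold? The known results fall into three groups.

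\begin{enumerate}
\item \textit{Energy minimizers.} For the Laplacian, minimizing free boundaries are smooth in the plane \cite{AC}, up to dimension four \cite{JS} and, according to the recent preprint \cite{OAI}, up to dimension six. A singular cone exists in $\R^7$ \cite{DJ}. See \cite{FY} for generic regularity and \cite{DNY} for quasilinear energies. Problem \eqref{P} has in general no energy and no known monotonicity formula.

\item \textit{Viscosity solutions, conditional results.} The regularity of flat or Lipschitz free boundaries goes back to Caffarelli, see \cite{CS}. De Silva's method \cite{DeS} was carried over to fully nonlinear operators in \cite{DFS,CVe} and to \eqref{P} in \cite{SRRV}.

\item \textit{Perron solutions.} Caffarelli \cite{Caf} constructed a \emph{minimal solution} as the infimum of a class of strict supersolutions, and obtained finite measure and almost everywhere regularity for its free boundary. Extensions are in \cite{W,DFS2,STV}. Existence holds for general $F$ \cite{CVe}, but the measure estimates require some form of concavity, as they do for singular perturbations \cite{RT,SJR}.

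Jerison and Kamburov \cite{JK} conjectured that Caffarelli's solutions are classical in the plane; see \cite[Remark 1.3]{AFS}. The closest work to ours is that of Abedin, Feldman and Stinson \cite{AFS}, who treat the Laplacian with Lipschitz $Q$. For the infimum of \emph{all} supersolutions in the plane, they use Weiss' formula to show that each free boundary point is either regular or has only blow-ups of the form $Q|x\cdot e|$. They do not describe the free boundary near points of the second kind.
\end{enumerate}

\subsection{Assumptions and main results}

We write $\mathscr P^\pm$ for the Pucci operators with constants $0<\lambda\le\Lambda$, and fix $\alpha\in(0,1)$.
\begin{itemize}
\item[(A1)] ({\bf Ellipticity}) $F(x,0)=0$ and $\Pm(X-Y)\le F(x,X)-F(x,Y)\le\Pp(X-Y)$.
\item[(A2)] ({\bf Coefficients}) $|F(x,X)-F(y,X)|\le C_F|x-y|^\alpha\|X\|$.
\item[(A3)] ({\bf Degeneracy}) Either $\mathcal H\equiv1$, or $\mathcal H$ is continuous and
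\begin{gather*}
L_1(|\xi|^p+\mathfrak a(x)|\xi|^q)\le\mathcal H(x,\xi)\le L_2(|\xi|^p+\mathfrak a(x)|\xi|^q),\\
|\mathcal H(x,\xi)-\mathcal H(y,\xi)|\le\omega_{\mathfrak a}(|x-y|)|\xi|^q .
\end{gather*}
Here $0<p\le q$, $0<L_1\le L_2$, $\mathfrak a\ge0$ is bounded and continuous, and $\omega_{\mathfrak a}$ is a modulus of continuity.
\item[(A4)] ({\bf Data}) $f$ is bounded and continuous, $Q\in C^{0,\alpha}$, and $\inf Q>0$.
\end{itemize}
A constant is \emph{universal} if it depends only on $n$ and on the quantities and bounds in (A1)--(A4). A point of $\FB(u)$ is \emph{regular} if, near it, $\Omega^+(u)$ is the strict epigraph of a $C^{1,\beta}$ function, with $\beta\in(0,\alpha]$ universal. The other points form the relatively closed set $\Sing(u)$.

Perron's method produces two kinds of solutions, which we call \emph{Caffarelli solutions} and \emph{least supersolutions} (Definition \ref{def:perron}). Our first result contains the conjecture of Jerison and Kamburov.

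\begin{theorem}[{\bf Caffarelli solutions are classical in the plane}]\label{T1}
Let $n=2$ and let $u$ be a Caffarelli solution of \eqref{P}. Then $\Sing(u)=\emptyset$. Moreover, $\nabla u$ extends continuously from $\Omega^+(u)$ to $\FB(u)$, where $|\nabla u|=Q$.
\end{theorem}

For a least supersolution, two pieces of the positivity set may touch; see \cite[Figure 1]{AFS}. Nothing worse can happen.

\begin{theorem}[{\bf At most two sheets}]\label{T2}
There are universal $r_0,C>0$ with the following property. Let $u$ be a least supersolution of \eqref{P} in $B_1\subset\R^2$ with $0\in\FB(u)$. Then, after a rotation,
\[
\Omega^+(u)\cap B_{r_0}=\big(\{x_2>g_+(x_1)\}\cup\{x_2<g_-(x_1)\}\big)\cap B_{r_0},
\]
where $g_-\le g_+$ and $\|g_\pm\|_{C^{1,\beta}}\le C$. The second piece may be empty. On each piece, $\nabla u$ is continuous up to the graph, where $|\nabla u|=Q$.
\end{theorem}

To our knowledge, both theorems are new even for the Laplacian. The restriction on the dimension is sharp.

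\begin{theorem}[{\bf Singularities in dimension three}]\label{T3}
For every $n\ge3$ there is a convex, positively homogeneous, uniformly elliptic $F=F(X)$ such that \eqref{P}, with $\mathcal H\equiv1$, $f\equiv0$ and $Q\equiv1$, has a $1$-homogeneous solution $U$ with
\[
\{U>0\}=\Big\{|x_3|<s_0\sqrt{x_1^2+x_2^2}\Big\},\qquad s_0>0 .
\]
This $U$ is both a least supersolution and a Caffarelli solution in $B_1$. Its singular set has dimension $n-3$.
\end{theorem}

In higher dimensions we therefore look for partial regularity. Let $\Omega$ be a bounded $C^2$ domain, let $0\le g\in C^2(\overline\Omega)$, and let $F=F(X)$. Consider either of the following families of data:
\begin{itemize}
\item[(a)] $\mathcal H,f,Q$ do not depend on $x$, and $(f_t,Q_t)=(f,Q)$ for $t>0$;
\item[(b)] $f,Q$ are Lipschitz, $\omega_{\mathfrak a}(r)\le Cr$, and $(f_t,Q_t)=(f-t,Q-t)$ for $0<t<\frac12\inf Q$.
\end{itemize}
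Let $u_t$ be the least supersolution with data $f_t,Q_t$ and boundary values $g+t$, given by Proposition \ref{prop:exist}.

\begin{theorem}[{\bf Generic partial regularity}]\label{T4}
There is a universal $\varepsilon>0$ such that:
\begin{itemize}
\item[(i)] for all $t$ outside a set of Hausdorff dimension at most $1-\varepsilon$,
\[
\Hm(\FB(u_t))<\infty\qquad\text{and}\qquad\Hm(\Sing(u_t))=0;
\]
\item[(ii)] for almost every $t$, the upper Minkowski dimension of $\Sing(u_t)$ is at most $n-1-\varepsilon$.
\end{itemize}
\end{theorem}

\subsection{Main obstacles and strategy}

\begin{enumerate}
\item {\bf Blow-ups are not known to be homogeneous.} We must classify general entire solutions. Suppose that a planar, $1$-Lipschitz least supersolution $w$, with $f=0$ and $Q=1$, vanishes at $(0,0)$ and $(1,0)$. Then $w\le|x_2|$ on the vertical sides of the rectangle $[0,1]\times[-R,R]$. For large $R$ this also holds on the horizontal sides. Since $|x_2|$ is a supersolution, $w$ vanishes on the segment between the two points. Hence the \emph{whole} zero set is convex. For the Laplacian, the convexity of each separate component is a classical consequence of the gradient bound.

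\item {\bf Minimality may be lost in the limit.} We therefore make this comparison before passing to the limit. There is no room to spare at the two endpoints. We need the gradient bound with its sharp constant and a H\"older rate, and a barrier that absorbs the error. For minimizers, gradient bounds of this type go back to \cite{AC,ACF}.

\item {\bf Without concavity there is no integration by parts.} For Theorem \ref{T4} we show instead that the singular points of \emph{all} the $u_t$ together form a porous set, and then slice this set in $t$. The use of monotone families follows \cite{FY}. Porosity is a familiar route to dimension bounds, see for instance \cite{KM}.
\end{enumerate}

\subsection{Further comments}

The cone of Theorem \ref{T3} has the shape of the cone of De Silva and Jerison \cite{DJ}. We obtain it by perturbing a self-similar solution of the heat equation, of the kind found in the flame model of Caffarelli and V\'azquez \cite{CVa}. For $n\ge3$ we do not know whether exceptional values of $t$ really occur in Theorem \ref{T4}, nor what the optimal dimension bound is.

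Section \ref{S2} contains the definitions and the quoted results, and Section \ref{S3} the basic properties of blow-ups. The gradient bound and the planar classification occupy Sections \ref{S4} and \ref{S5}. Theorems \ref{T1} and \ref{T2} are proved in Section \ref{S6}, Theorem \ref{T3} in Section \ref{S7}, and Theorem \ref{T4} in Section \ref{S8}. The Appendix constructs least supersolutions.

\section{Preliminaries and auxiliary results}\label{S2}

Test functions $\varphi$ are of class $C^2$.

\begin{definition}
A continuous $v\ge0$ is a \emph{supersolution} of \eqref{P} if, whenever $\varphi$ touches $v$ from below at $x_0$,
\[
\G[\varphi](x_0)\le f(x_0)\ \text{ if }v(x_0)>0,\qquad|\nabla\varphi(x_0)|\le Q(x_0)\ \text{ if }v(x_0)=0 .
\]
It is a \emph{viscosity solution} if, in addition, $\G[v]\ge f$ in $\Omega^+(v)$ in the viscosity sense, and $|\nabla\varphi(x_0)|\ge Q(x_0)$ whenever $\varphi^+$ touches $v$ from above at $x_0\in\FB(v)$ with $\nabla\varphi(x_0)\ne0$.
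\end{definition}

\begin{definition}
An \emph{upper barrier} in an open set $D\Subset\Omega$ is a function $\Psi\in C(\overline D)$ which, near each point of $D$, either vanishes identically or equals $\Phi^+$, where $\Phi\in C^2$, $\G[\Phi]<f$, and $0<|\nabla\Phi|<Q$ on $\{\Phi=0\}$.
\end{definition}

Upper barriers are supersolutions. Let $v$ be a supersolution in $\Omega$, and let $v'\in C(\overline D)$ be a supersolution in $D$ with $v\le v'$ on $\partial D$. Replacing $v$ by $\min\{v,v'\}$ in $D$ gives another supersolution. We call this \emph{gluing} $v'$ to $v$.

\begin{definition}\label{def:perron}
A viscosity solution $u$ is a \emph{least supersolution} if
\begin{equation}\label{min}
u\le v\text{ on }\partial D\quad\Longrightarrow\quad u\le v\text{ in }D
\end{equation}
for every open $D\Subset\Omega$ and every $v\in C(\overline D)$ which is a supersolution in $D$.

It is a \emph{Caffarelli solution} if $u=\inf_{v\in\mathcal A}v$ for a family $\mathcal A$ of supersolutions with the following properties.
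\begin{itemize}
\item[(C1)] $\mathcal A$ is closed under finite minima and under gluing of upper barriers.
\item[(C2)] If $v\in\mathcal A$ and $x_0\in\FB(v)$, then either $v(x)=o(|x-x_0|)$, or $x_0$ is in the closure of the interior of $\{v=0\}$ and $\limsup_{x\to x_0}v(x)/|x-x_0|<Q(x_0)$.
\end{itemize}
In both cases we call $u$ a \emph{Perron solution}.
\end{definition}

\begin{remark}
In the one-phase case, the admissible supersolutions of \cite{Caf,CS,W,DFS2,STV,CVe} satisfy (C1) and (C2). They are also required to lie above a strict minorant $\underline u\ge0$. The slope of $\underline u$ exceeds $Q$ on $\FB(\underline u)$, and $u\ge\underline u$ is a supersolution, so $\underline u$ vanishes near $\FB(u)$. Thus the minimal solutions of these papers, when the equation has the form \eqref{P}, are Caffarelli solutions near each free boundary point. Likewise, the smallest supersolutions of \cite{AFS} are least supersolutions near each free boundary point.
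\end{remark}

By (C1) and Dini's theorem, a Caffarelli solution is a locally uniform limit of members of $\mathcal A$. To treat both notions together we single out some zeros of $u$. For a least supersolution, an \emph{anchor} is any zero. For a Caffarelli solution, an \emph{anchor} is an interior point of $\{v=0\}$ for some $v\in\mathcal A$.

\begin{lemma}\label{lem:comp}
Let $u$ be a Perron solution.
\begin{itemize}
\item[(i)] Let $\Psi$ be an upper barrier in $D$. Suppose that each point of $\partial D$ is an anchor or satisfies $u<\Psi$. Then $u\le\Psi$ in $D$, and the interior points of $D\cap\{\Psi=0\}$ are anchors.
\item[(ii)] In an open set without anchors, $\G[\varphi]\le f$ at every point where $\varphi$ touches $u$ from below with $\nabla\varphi\ne0$.
\end{itemize}
\end{lemma}

\begin{proof}
Both claims are immediate for least supersolutions, so let $u=\inf\mathcal A$. In (i), each point of $\partial D$ has a neighborhood in $\partial D$ on which some member of $\mathcal A$ is at most $\Psi$. Take a finite minimum and glue $\Psi$ to it. In (ii), condition (C2) shows that each $v\in\mathcal A$ is $o(|x-x_0|)$ at each of its zeros $x_0$ in the given set. So the claim holds for $v$, and it passes to locally uniform limits.
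\end{proof}

\begin{lemma}\label{lem:auto}
A supersolution $u$ which satisfies \eqref{min} and $\G[u]\ge f$ in $\Omega^+(u)$ is a viscosity solution.
\end{lemma}

\begin{proof}
Suppose that $\varphi^+$ touches $u$ from above at $x_0\in\FB(u)$, with $0<|\nabla\varphi(x_0)|<Q(x_0)$. Choose $\eta$ small, then $K$ large, then $\rho$ small. The function
\[
\Psi=\big((1+\eta)\varphi-K\varphi^2+|x-x_0|^4-\rho^4\big)^+
\]
is an upper barrier in $B_\rho(x_0)$, and $u\le\Psi$ on $\partial B_\rho(x_0)$. By \eqref{min}, $u$ vanishes near $x_0$, a contradiction.
\end{proof}

The rescaling $u_{x_0,r}(x):=u(x_0+rx)/r$ solves \eqref{P} with data
\[
rF(x_0+rx,X/r),\qquad\mathcal H(x_0+rx,\xi),\qquad rf(x_0+rx),\qquad Q(x_0+rx).
\]
For $r\le1$ this preserves (A1)--(A4). So do rotations and, with a universal change of constants, division of $u$ by a number comparable to $1$. By (A3), for each $\tau>0$ there is $C_\tau$ such that, wherever $|\nabla\varphi|\ge\tau$,
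\begin{equation}\label{strict}
\Pm(D^2\varphi)>C_\tau\|f\|_\infty\ \Rightarrow\ \G[\varphi]>f,\qquad
\Pp(D^2\varphi)<-C_\tau\|f\|_\infty\ \Rightarrow\ \G[\varphi]<f .
\end{equation}
We fix a universal $\gamma>0$ with $\Pm(D^2|x|^{-\gamma})\ge|x|^{-\gamma-2}$. The exponent $\beta$ may be decreased finitely many times below. We quote two results.

\begin{theorem}[{\bf Interior estimates}]\label{thm:int}
If $\G[v]=f$ in $B_1$, then $\|v\|_{C^{1,\beta}(B_{1/2})}\le C(\|v\|_\infty+1)$. If also $v\ge0$, then $\sup_{B_{1/2}}v\le C(\inf_{B_{1/2}}v+1)$. The constant $C$ is universal.
\end{theorem}

The first estimate is in \cite{SR,DeF}, and in \cite{CC} for $\mathcal H\equiv1$. The second is the Harnack inequality of \cite{IS16}.

\begin{theorem}[{\bf Flatness implies $C^{1,\beta}$}]\label{thm:flat}
There are universal $\bar\varepsilon,\bar r,C>0$ with the following property. Let $u$ be a viscosity solution in $B_r(x_0)$, with $x_0\in\FB(u)$ and $r\le\bar r$. Suppose that
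\[
(x_n-\bar\varepsilon)^+\le u_{x_0,r}/Q(x_0)\le(x_n+\bar\varepsilon)^+\quad\text{in }B_1 .
\]
Then $\{u_{x_0,r}>0\}=\{x_n>\phi(x')\}$ in $B_{1/2}$, with $\|\phi\|_{C^{1,\beta}}\le C$.
\end{theorem}

This is \cite[Theorem 1.3]{SRRV} after rescaling. For $\mathcal H\equiv1$ see \cite{DeS,DFS} and \cite[\S1.2.2]{CVe}.

\section{Lipschitz regularity, non-degeneracy and blow-ups}\label{S3}

The arguments in this section are of a standard type, see \cite{CS}. Write $d(x)=\dist(x,\{u=0\})$.

\begin{lemma}\label{lem:growth}
There are universal $C,c_0>0$ such that, after decreasing $\bar r$, the following holds.
\begin{itemize}
\item[(i)] If $u$ is a viscosity solution, $0<d(x)\le1$ and $B_{2d(x)}(x)\subset\Omega$, then $|\nabla u(x)|\le C$.
\item[(ii)] If $u$ is a Perron solution, $B_r(x)\Subset\Omega$, $r\le\bar r$, and $u\le c_0r$ on $\partial B_r(x)$, then $B_{r/2}(x)$ consists of anchors.
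\end{itemize}
\end{lemma}

\begin{proof}
(i) Let $v=u_{x,d(x)}$ and $m=\inf_{B_{1/2}}v$. If $m$ is large, then $m(|z|^{-\gamma}-1)/(2^\gamma-1)$ lies below $v$ in $B_1\setminus B_{1/2}$, by \eqref{strict}. It then touches $v$ from below at a zero on $\partial B_1$, so $m\le C\sup Q$. Now apply both parts of Theorem \ref{thm:int}.

(ii) For small universal $c$ and $\bar r$, the function $c(2^\gamma-|z|^{-\gamma})^+$ is an upper barrier in $B_1$ for the problem solved by $u_{x,r}$. Apply Lemma \ref{lem:comp}(i).
\end{proof}

Fix a small universal $\varepsilon_1>0$. We say that a Perron solution is \emph{flat in $B_r(x_0)$} if $x_0\in\FB(u)$, $r\le\bar r$, $B_{2r}(x_0)\subset\Omega$, and
\[
\|u_{x_0,r}-Q(x_0)(x\cdot\nu)^+\|_{L^\infty(B_2)}<\varepsilon_1\quad\text{for some unit vector }\nu .
\]
By Lemma \ref{lem:growth}(ii), $u_{x_0,r}$ then vanishes in $B_1\cap\{x\cdot\nu\le-\bar\varepsilon/2\}$. Hence Theorem \ref{thm:flat} applies in every ball in which $u$ is flat.

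Let $u_k$ be Perron solutions in $B_{R_kr_k}(x_k)$ of problems with the same universal constants. Assume that $x_k\in\FB(u_k)$, $r_k\to0$ and $R_k\to\infty$. Put $w_k=(u_k)_{x_k,r_k}$, and let $f_k,Q_k$ be the rescaled data. By Lemma \ref{lem:growth}(i), along a subsequence $w_k\to w$ locally uniformly in $\R^n$, and $Q_k$ tends to a constant $Q_\infty$. We call $w$ a \emph{blow-up limit}. Its Lipschitz constant is universally bounded.

\begin{lemma}\label{lem:blow}
In this situation the following holds.
\begin{itemize}
\item[(i)] In $\{w>0\}$ we have $\Pm(D^2w)\le0\le\Pp(D^2w)$, and $\nabla w_k\to\nabla w$ locally uniformly.
\item[(ii)] If $w<c_0r$ on $\partial B_r(x)$, then $B_{r/2}(x)$ consists of anchors of $w_k$ for large $k$. In particular $0\in\FB(w)$.
\item[(iii)] Every zero of $w$ is a limit of anchors of $w_k$.
\item[(iv)] $w\ge c\,\dist(\cdot,\{w=0\})$ for a universal $c>0$.
\end{itemize}
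\end{lemma}

\begin{proof}
By \eqref{strict}, the inequalities in (i) hold for test functions with non-zero gradient. This suffices for each of them, by the proof of \cite[Lemma 6]{IS13}. The gradients converge by Theorem \ref{thm:int}. Part (ii) follows from Lemma \ref{lem:growth}(ii), and (iv) follows from (ii) and the Harnack inequality.

Suppose that a ball centered at a zero of $w$ contains no anchors of $w_k$, along a subsequence. By Lemma \ref{lem:comp}(ii) and the argument for (i), $\Pm(D^2w)\le0$ in the whole ball. The strong maximum principle gives $w\equiv0$ there, contradicting (ii). This proves (iii).
\end{proof}

By (iii), every point of $\FB(w)$ is a limit of points of $\FB(w_k)$. A diagonal argument then shows that the class of pairs $(w,Q_\infty)$ is closed under rescaling at free boundary points and under limits.

\begin{lemma}\label{lem:half}
If a blow-up limit $w$ vanishes in $\{x_n\le0\}$, then $w_{0,r}\to Q_\infty x_n^+$ as $r\to0$.
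\end{lemma}

\begin{proof}
Let $B_r^+=B_r\cap\{x_n>0\}$. The quantity $\theta(r)=\sup_{B_r^+}w/x_n$ decreases to some $\theta$ as $r\downarrow0$. The function $h_r=\theta(r)x_n-w_{0,r}$ is non-negative in $B_1^+$ and satisfies $\Pm(D^2h_r)\le0$ there. Suppose that $h_r\ge c>0$ on a fixed ball, along a sequence $r\to0$. The weak Harnack inequality and the Hopf barrier then give $h_r\ge c'x_n$ in $B^+_{1/2}$. So $\theta(r/2)\le\theta(r)-c'$, which is impossible. Hence $w_{0,r}\to\theta x_n^+$. This is again a blow-up limit, say of $w_k$, and so $\theta>0$.

Suppose that $\theta\ne Q_\infty$. Take $\theta'$ strictly between them and $K$ large, and work in a small ball $B_\rho$. If $\theta>Q_\infty$, then $\varphi=\theta'x_n+Kx_n^2-|x'|^2$ touches $\theta x_n^+$ strictly from below at $0$. Thus $w_k-\varphi$ has an interior minimum, which is impossible for a supersolution.

If $\theta<Q_\infty$, consider the upper barrier $\Psi=(\theta'x_n-Kx_n^2+|x'|^2-\tau)^+$. For small $\tau>0$ we have $\Psi>\theta x_n^+$ on $\partial B_\rho\cap\{x_n\ge-\tau\}$. For large $k$, the rest of $\partial B_\rho$ consists of anchors, by Lemma \ref{lem:blow}(ii). So $w_k\le\Psi$, and $w_k$ vanishes near $0$. This is again a contradiction.
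\end{proof}

\section{A sharp gradient estimate in the plane}\label{S4}

In Sections \ref{S4}--\ref{S6} we take $n=2$. On the strip $\{(\sigma,y):0<\sigma<1\}$ set
\[
s=\sigma(1-\sigma),\qquad E(\sigma,y)=s^je^{4jy}.
\]
We have $|\nabla\log E|^2=j^2s^{-2}(1-4s+16s^2)\ge\frac34j^2s^{-2}$ and $0>(\log s)''\ge-s^{-2}$. Hence, for a large universal integer $j\ge2$,
\begin{equation}\label{E}
\Pm(D^2E)\ge Es^{-2}\big(\tfrac34\lambda j^2-\Lambda j\big)\ge E .
\end{equation}

\begin{proposition}\label{prop:grad}
Let $u$ be a viscosity solution in $B_{4R}(a)\subset\R^2$, with $R\le1$ and $u(a)=0$. Then, for a universal $C$,
\[
|\nabla u(x)|\le Q(a)+C\big(|x-a|/R\big)^\beta\quad\text{in }B_R(a)\cap\Omega^+(u).
\]
\end{proposition}

\begin{proof}
We may take $a=0$ and $R=1$. Let $\omega(r)$ be the supremum of $(|\nabla u|-Q(0))^+$ over $B_r\cap\Omega^+(u)$, or $0$ if this set is empty. By Lemma \ref{lem:growth}(i), $\omega(1)\le C$. By iteration, it suffices to find a universal $\vartheta>0$ such that
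\[
\omega(r/10)\le\max\{(1-\vartheta)\omega(r),\,r^\alpha/\vartheta\}\quad\text{for all }r\le1 .
\]
Suppose that this fails for $u_k$, $r_k$ and $\vartheta_k\to0$. Put $\omega_k=\omega(r_k)$ and $\ell_k=Q_k(0)+\omega_k$. Then $r_k^\alpha=o(\omega_k)$, and $u_k$ is $\ell_k$-Lipschitz in $B_{r_k}$. Moreover, $|\nabla u_k(z_k)|=\ell_k-o(\omega_k)$ at some $z_k\in B_{r_k/10}\cap\Omega^+(u_k)$. Let
\[
\rho_k=u_k(z_k)/\ell_k\le r_k/10,\qquad v_k=(u_k)_{z_k,\rho_k}/\ell_k .
\]
Then $v_k$ is $1$-Lipschitz in $B_9$ and $v_k(0)=1$. After a rotation, $\partial_2v_k(0)=1-o(\omega_k)$. The right-hand side of the equation for $v_k$ is $o(\omega_k)$. Its free boundary datum is at most $1-c\omega_k$ in $B_9$.

\smallskip
{\bf Step 1: $v_k$ is almost affine near $S=[-\frac12,\frac12]\times\{0\}$.} We have $v_k\ge\frac12$ on $S$. By Theorem \ref{thm:int} there is a universal $\tau\in(0,\frac1{10})$ such that $\partial_2v_k\ge\frac12$ in $B_{4\tau}(z)$ whenever $z\in S$ and $\partial_2v_k(z)\ge\frac34$. In such a ball, $v_k$ solves a uniformly elliptic equation $F_k(x,D^2v_k)=\tilde f$, with $\tilde f$ continuous and $\|\tilde f\|_\infty=o(\omega_k)$.

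In the plane, equations with frozen coefficients have interior $C^{1,1}$ estimates by Nirenberg's theorem \cite[Chapter 4]{FR}. So $v_k\in W^{2,2}_{\rm loc}$ in this ball, by \cite[Theorem 7.1]{CC}, and $a_{il}\partial_{il}v_k=\tilde f$ a.e., with measurable $\lambda I\le(a_{il})\le\Lambda I$. Divide by $a_{11}$ and differentiate in $x_2$. We find that $h=1-\partial_2v_k\ge0$ is a weak solution of the uniformly elliptic equation
\[
\partial_1(\partial_1h)+\partial_2\Big(\frac{2a_{12}}{a_{11}}\partial_1h+\frac{a_{22}}{a_{11}}\partial_2h\Big)=-\partial_2\Big(\frac{\tilde f}{a_{11}}\Big).
\]
The Harnack inequality \cite[Theorems 8.17, 8.18]{GT} bounds $h$, the Caccioppoli inequality bounds $\nabla h$, and the equation then bounds $\partial_{11}v_k$. Thus
\[
\sup_{B_\tau(z)}h+\|D^2v_k\|_{L^2(B_\tau(z))}\le C\big(h(z)+\|\tilde f\|_\infty\big).
\]
Start from $z=0$ and repeat this finitely many times along $S$. In the $\tau/2$-neighborhood of $S$ we obtain $\|h\|_\infty+\|D^2v_k\|_{L^2}=o(\omega_k)$. By the Poincar\'e and Sobolev inequalities,
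\[
v_k(x_1,0)=1+b_kx_1+o(\omega_k)\quad\text{on }S.
\]
Here $b_k\to0$, because $|\partial_1v_k|^2\le2h$.

\smallskip
{\bf Step 2: comparison.} Let $P_k=1+b_kx_1+x_2$ and $D=(-\frac12,\frac12)\times(-2,0)$. The Lipschitz bound gives $v_k-P_k\ge-o(\omega_k)$ in $\overline D$. The bound on $h$ gives $v_k-P_k=o(\omega_k)$ at $z_*=(0,-\tau/4)$. Set
\[
\zeta(x)=E(x_1+\tfrac12,-x_2)-4^{-j},\qquad\varphi_k=P_k+\eta\omega_k\zeta ,
\]
with $\eta>0$ small and fixed. Since $\zeta(z_*)>0$, for large $k$ the minimum of $v_k-\varphi_k$ over $\overline D$ is negative and is attained where $\zeta>0$. This excludes the top and the vertical sides of $D$. The bottom is excluded because $\varphi_k<0$ there.

So a vertical translate of $\varphi_k$ touches $v_k$ from below at an interior point. At that point,
\[
|\nabla\varphi_k|\ge1-C\eta\omega_k>\max\{1-c\omega_k,\tfrac12\},\qquad\Pm(D^2\varphi_k)\ge4^{-j}\eta\omega_k,
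\]
by \eqref{E}. The first inequality shows that the point is not a zero of $v_k$. The second then contradicts the equation, by \eqref{strict}.
\end{proof}

Let $w_k\to w$ be as in Section \ref{S3}, and fix a ball $B$. By Proposition \ref{prop:grad} there are $\delta_k\downarrow0$ such that
\begin{equation}\label{cone}
w_k(x)\le Q_k(a)|x-a|+\delta_k|x-a|^{1+\beta}\quad\text{whenever }x,a\in B\text{ and }w_k(a)=0 .
\end{equation}
The proposition also shows that $w$ is $Q_\infty$-Lipschitz.

\section{Classification of planar blow-ups}\label{S5}

Let $a=(0,0)$ and $b=(1,0)$. Let $\Gamma$ be a short circular arc from $a$ to $b$ with small curvature $\kappa\ge0$; for $\kappa=0$ it is the segment. Parametrize it with constant speed by $\mathbf c:[0,1]\to\Gamma$, and let $\nu$ be one of its two unit normal fields. For $R\ge1$ put
\[
D=\{\mathbf c(\sigma)+y\nu(\sigma):0<\sigma<1,\ 0<y<R\}.
\]
As $\kappa\to0$, the coordinates $(\sigma,y)$ converge smoothly to Cartesian ones. They satisfy $|\nabla y|=1$ and $\nabla y\perp\nabla\sigma$. We always have $D^2y\le\kappa I$, and $D^2y\le0$ if $\nu$ points towards the center of the circle.

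\begin{lemma}[{\bf A barrier with two tips}]\label{lem:bar}
Given $R\ge1$, there are $\kappa_0,\delta_0,C>0$ and $K\ge2$, depending only on $R$ and universal constants, with the following property. Suppose that $\kappa\le\kappa_0$, $0<\delta\le\delta_0$, and
\[
D^2y\le\delta I\ \text{ in }D,\qquad\|f\|_\infty+\|Q-1\|_{C^{0,\beta}(\overline D)}\le\delta .
\]
Then there is $\Phi\in C^2(D)\cap C(\overline D)$ such that:
\begin{itemize}
\item[(i)] $\Phi^+$ is an upper barrier in $D$, and $|\Phi-y|\le C\delta$;
\item[(ii)] $\Phi<0$ on $\Gamma\setminus\{a,b\}$;
\item[(iii)] $\Phi=Q(a)y+K\delta y^{1+\beta}$ on $\{\sigma=0\}$, and $\Phi=Q(b)y+K\delta y^{1+\beta}$ on $\{\sigma=1\}$.
\end{itemize}
\end{lemma}

\begin{proof}
With $s=\sigma(1-\sigma)$ and $\varrho=\sqrt{s^2+y^2}$, define
\[
m=s^{1+\beta}+AE,\qquad\chi=\varrho^\beta(2\varrho-y),\qquad\psi=\chi-Mm .
\]
We first compute in the variables $(\sigma,y)$. The function $(s^{1+\beta})''$ is at least $cs^{\beta-1}$ for small $s$, and is bounded elsewhere. By \eqref{E} we can fix $A$ so that $\Pm(D^2m)\ge cs^{\beta-1}$. Since $|D^2\chi|\le C\varrho^{\beta-1}\le Cs^{\beta-1}$, we can then fix $M>2$ so that $\Pp(D^2\psi)\le-2s^{\beta-1}$. Also $|\nabla\psi|\le C$ and $|D^2\psi|\le Cs^{\beta-1}$. So, for small $\kappa_0$, in the variables $x$ we still have
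\[
\Pp(D^2\psi)\le-s^{\beta-1}\le-1 .
\]

Let $\ell(\sigma)=(1-\sigma)Q(a)+\sigma Q(b)$ and
\[
\Phi=\ell(\sigma)y+K\delta\psi .
\]
We will choose $K$ large and then $\delta_0$ small. Properties (ii), (iii) and the bound on $\Phi-y$ follow from the formula. In the rest of the proof, $C$ does not depend on $K$.

We have $|\ell-1|\le\delta$ and $|\ell'|\le\delta$, so $D^2(\ell y)\le C\delta I$. Therefore $\Pp(D^2\Phi)\le(C-K)\delta$, while $|\nabla\Phi|\ge\partial_y\Phi\ge\frac12$. By \eqref{strict}, $\G[\Phi]<f$ for large $K$.

Now let $x\in D$ be a zero of $\Phi$. Since $\chi\ge0$, at this point $y\le CK\delta s^{1+\beta}$. Consequently
\[
\partial_y\psi\le\partial_y\chi=-\varrho^\beta+O(y\varrho^{\beta-1})\le-\tfrac12s^\beta,\qquad|\partial_\sigma\Phi|\le CK\delta s^\beta .
\]
Since the coordinates are orthogonal, for small $\delta_0$ we get
\[
|\nabla\Phi|\le\partial_y\Phi+C|\partial_\sigma\Phi|^2\le\ell(\sigma)-\tfrac14K\delta s^\beta .
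\]
The point $x$ is within distance $Cs$ of $a$ or $b$, so $|\ell(\sigma)-Q(x)|\le C\delta s^\beta$. Hence $|\nabla\Phi(x)|<Q(x)$ for large $K$.
\end{proof}

\begin{lemma}\label{lem:close}
Let $w$ be a planar blow-up limit with $Q_\infty=1$. Suppose that, after a rigid motion and a rescaling, $w(a)=w(b)=0$.
\begin{itemize}
\item[(i)] If $w<R$ on $[0,1]\times\{-R,R\}$ for some $R\ge1$, then $w=0$ on the segment $[a,b]$.
\item[(ii)] If $w=\theta x_2$ in $\{x_2>0\}$, with $\theta>0$, then $\theta=1$.
\end{itemize}
\end{lemma}

\begin{proof}
By Lemma \ref{lem:blow}(iii), after similarities tending to the identity we may assume that $a$ and $b$ are anchors of $w_k$. Choose $\delta_k\to0$ so that, on a large fixed ball, \eqref{cone} holds and $\|f_k\|_\infty+\|Q_k-1\|_{C^{0,\beta}}\le\delta_k$.

We apply Lemma \ref{lem:bar} on the upper and lower sides $D^\pm$ of an arc $\Gamma$, with parameters $\delta^\pm\ge\delta_k$. By property (ii), the two functions $\Phi^+$ together form an upper barrier $\Psi$ in $D^+\cup D^-\cup(\Gamma\setminus\{a,b\})$. By \eqref{cone} and property (iii), $w_k<\Psi$ on the lateral sides, except at the anchors $a$ and $b$. So Lemma \ref{lem:comp}(i) gives
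\begin{equation}\label{ends}
w_k<\Psi\text{ on both ends }\{y=R\}\quad\Longrightarrow\quad w_k=0\text{ on }\Gamma .
\end{equation}

For (i), take $\kappa=0$ and $\delta^\pm=\delta_k$. Then $\Psi\to|x_2|$, and \eqref{ends} applies for large $k$.

For (ii), recall that $w$ is $1$-Lipschitz. So $\theta\le1$, and $w\le|x_2|$ everywhere. Suppose that $\theta<1$. Take $R=1$ and an arc $\Gamma\subset\{x_2\ge0\}$ of small fixed curvature $\kappa>0$. Take $\delta^+=\kappa$ and $\delta^-=\delta_k$. The second choice is allowed because the lower normal points towards the center.

On the upper end, $w\le\theta(1+\kappa)<1-C\kappa\le\Psi$ if $\kappa$ is small. On the lower end we have $|x_2|<1$, since the normal to $\Gamma$ is not vertical at $a$ or $b$. There $w<1$, while $\Psi\to1$. By \eqref{ends}, $w$ vanishes on $\Gamma$, contradicting $\theta>0$.
\end{proof}

\begin{theorem}[{\bf Classification}]\label{thm:class}
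After a rotation, every planar blow-up limit has the form
\[
w=Q_\infty\big(x_2^++(-x_2-l)^+\big),\qquad l\in[0,\infty].
\]
\end{theorem}

\begin{proof}
Normalize $Q_\infty=1$ and let $Z=\{w=0\}$.

\smallskip
{\bf Step 1: $Z$ is convex.} Take two points of $Z$, which we may assume to be $a$ and $b$. Suppose first that $w(0,y)=y$ for all $y>0$. The Lipschitz bound gives $w(x)\ge y-|x-(0,y)|$, and letting $y\to\infty$ we get $w\ge x_2$. By the strong maximum principle $w=x_2$ in $\{x_2>0\}$, so $[a,b]\subset Z$. The same holds if $w(0,-y)=y$ for all $y>0$.

Otherwise $w(0,y_0)=y_0-\tau$ for some $y_0,\tau>0$. For $x_1\in[0,1]$ and all large $R$,
\[
w(x_1,R)\le y_0-\tau+\sqrt{1+(R-y_0)^2}<R .
\]
Likewise $w(x_1,-R)<R$. Now Lemma \ref{lem:close}(i) gives $[a,b]\subset Z$.

\smallskip
{\bf Step 2: $Z$ contains a line.} If not, $Z$ has two non-parallel supporting lines, and so lies in a sector of opening less than $\pi$. Place the vertex at the origin and the bisector along $-e_2$. By Lemma \ref{lem:blow}(iv), $w\ge c|x|$ in $\{x_2\ge0\}$.

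Let $\theta=\inf_{\{x_2>0\}}w/x_2$ and $h=w-\theta x_2\ge0$. For small $\tau>0$ we have $h\ge c|x|/2$ in $\{0\le x_2\le\tau|x|\}$. The Harnack inequality along half circles then gives $h\ge c'|x|$ in the whole upper half-plane. This contradicts the definition of $\theta$.

\smallskip
{\bf Step 3: conclusion.} Thus $Z$ is a line, a strip or a half-plane, and $0\in\partial Z$. Each component of $\{w>0\}$ is a half-plane, say $\{x_2>0\}$. Krylov's boundary estimate \cite[Lemma 3.1]{SS} gives
\[
|w-\theta x_2|\le CR^{-\beta}|x|^{1+\beta}\quad\text{in }B_R^+,\qquad\theta=\partial_2w(0^+).
\]
Letting $R\to\infty$ we get $w=\theta x_2$ there, and $\theta=1$ by Lemma \ref{lem:close}(ii).
\end{proof}

\section{Regularity of the free boundary in the plane}\label{S6}

We first check the assertions about $\nabla u$. Let $x_0$ be a regular point of a planar Perron solution, with inner normal $\nu$, and let $z_k\to x_0$ within $\Omega^+(u)$. Blow up at a zero nearest to $z_k$, with $r_k=d(z_k)$. By Theorem \ref{thm:class} the limit is $Q(x_0)(x\cdot\nu)^+$. Lemma \ref{lem:blow}(i) then gives $\nabla u(z_k)\to Q(x_0)\nu$.

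\begin{proof}[{\bf Proof of Theorem \ref{T1}}]
Suppose that $0\in\Sing(u)$, and normalize $Q(0)=1$. Then $u$ is flat in no ball centered at $0$. By Theorem \ref{thm:class}, every limit of $u_{0,r}$ as $r\to0$ has the form $|x\cdot\nu|$. Since each $v\in\mathcal A$ lies above $u$, condition (C2) forces $v(0)>0$.

On the other hand, anchors accumulate at $0$, by Lemma \ref{lem:blow}(iii). So there are $v_k\in\mathcal A$ with
\[
0<\rho_k:=\dist(0,\{v_k=0\})\to0 .
\]
The supersolutions $\tilde v_k=(v_k)_{0,\rho_k}$ are positive in $B_1$ and have a zero on $\partial B_1$. After a rotation, along a subsequence,
\begin{equation}\label{wedge}
\tilde v_k\ge u_{0,\rho_k}\ge|x_2|-o(1)\quad\text{in }\overline B_3 .
\end{equation}

Let $z=e_2/4$. Compare $\tilde v_k$ with a small multiple of $|x-z|^{-\gamma}-(3/4)^{-\gamma}$ in the annulus $B_{3/4}(z)\setminus B_{1/8}(z)\subset B_1$. This gives $\tilde v_k\ge2\tau$ in $B_{1/4}$, for a fixed $\tau\in(0,\frac14)$ and large $k$.

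In $B_3\setminus B_\tau$ consider
\[
\varphi=x_2+\eta\big(|x|^{-\gamma}-2^{-\gamma}\big).
\]
Fix $\eta>0$ small. For large $k$ we have $\varphi\le\tilde v_k$ on both boundary circles, and $\varphi$ is a strict subsolution of the equation, by \eqref{strict}. At a zero of $\tilde v_k$ we have $x_2=o(1)$, by \eqref{wedge}. Therefore, at such a zero,
\[
|\nabla\varphi|^2=1+\eta^2\gamma^2|x|^{-2\gamma-2}+o(1)>Q(\rho_kx)^2 .
\]
So $\tilde v_k-\varphi$ has no interior minimum, and $\tilde v_k\ge\varphi$. At the zero on $\partial B_1$ this reads $0\ge\eta(1-2^{-\gamma})-o(1)$, a contradiction.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{T2}}]
Normalize $Q(0)=1$. There is a universal $d_0>0$ such that
\begin{equation}\label{nocrit}
|\nabla u|\ge\tfrac12\quad\text{in }\Omega^+(u)\cap B_{d_0}.
\end{equation}
Indeed, suppose that this fails for $u_k$ at points $z_k\to0$. Blow up at a zero nearest to $z_k$, with $r_k=d(z_k)$. By Lemma \ref{lem:blow}(iii), the rescaled points converge, along a subsequence, to a point where $w>0$. There $|\nabla w|=1$ by Theorem \ref{thm:class}, which contradicts Lemma \ref{lem:blow}(i).

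Now take any solutions $u_k$ as in the statement and any $r_k\to0$. Along a subsequence and after a rotation,
\[
w_k=(u_k)_{0,r_k}\to w=x_2^++(-x_2-l)^+ .
\]
It suffices to show that, for large $k$, $w_k$ has the stated structure in $B_1$ with a universal $C^{1,\beta}$ bound.

By \eqref{nocrit} and a partition of unity, there is a smooth vector field $X$ on $\{w_k>0\}\cap B_{21}$ with $|X|\le1$ and $X\cdot\nabla w_k\ge\frac14$. Let $\tau_k=\|w_k-w\|_{L^\infty(B_{21})}+1/k$. Since $w_k$ increases along the flow of $X$, the flow from a point of $\{w_k>0\}\cap B_{20}$ exists for time $4\tau_k$. It ends at a point where $w_k>\tau_k$, and hence $w>0$.

The endpoint depends continuously on the starting point, and lies either in $\{x_2>0\}$ or in $\{x_2<-l\}$. This splits $\{w_k>0\}\cap B_{20}$ into two disjoint open sets
\[
V_k^+\subset\{x_2>-4\tau_k\},\qquad V_k^-\subset\{x_2<-l+4\tau_k\}.
\]

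Let $w_k^\pm=w_k\mathbf 1_{V_k^\pm}$. Since $w_k=0$ on $\partial V_k^\pm\cap B_{20}$, these functions are continuous supersolutions. They satisfy \eqref{min}, as one sees by applying \eqref{min} to $w_k$ in $D\cap V_k^\pm$. By Lemma \ref{lem:auto} they are least supersolutions.

We have $w_k^+\to x_2^+$ uniformly. So $w_k^+$ is flat in a ball of radius $4$ centered at one of its free boundary points near $0$; in the original variables this radius is less than $\bar r$. Theorem \ref{thm:flat} gives $g_+$. If $l\le2$, we obtain $g_-$ in the same way, using a ball of radius $8$ centered near $(0,-l)$. If $l>2$, then $V_k^-$ misses $B_1$ and we take $g_-\equiv-2$. Finally, $g_-\le g_+$ because the two sets are disjoint.
\end{proof}

\section{A singular free boundary in dimension three}\label{S7}

\begin{proof}[{\bf Proof of Theorem \ref{T3}}]
Let $X'$ be the upper left $2\times2$ block of $X$. For a small $\mu>0$ set
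\[
F(X)=\lambda_{\max}(X')+\mu\,\lambda_{\min}(X')+\sum_{i\ge3}X_{ii}.
\]
This is a maximum of linear operators with ellipticity constants $\mu$ and $1$. Let $r=\sqrt{x_1^2+x_2^2}$ and $z=x_3$. For a function $V(r,z)$,
\begin{equation}\label{L}
F(D^2V)\ge\mathcal LV:=V_{zz}+\frac{V_r}r+\mu V_{rr},\qquad\text{with equality if }V_{rr}\le\frac{V_r}r .
\end{equation}

{\bf Step 1: the cone.} Let $\phi$ be an even solution on $\R$ of
\[
(1+\mu s^2)\phi''+\phi-s\phi'=0,\qquad\phi(0)=h_0>0 .
\]
The function $h=\phi-s\phi'$ satisfies $h'=sh/(1+\mu s^2)$, so $h=h_0(1+\mu s^2)^{1/(2\mu)}\ge h_0$. For $\mu\le\frac12$ it follows that $\phi''\le-h_0$. Thus $\phi$ has exactly two zeros $\pm s_0$, both simple. Choose $h_0$ so that $h^2+\phi'^2=1$ at these zeros. These objects depend continuously on $\mu\in[0,\frac12]$, so all constants below are independent of $\mu$.

Let $\widehat U(r,z)=r\phi(z/r)$ and $U=\widehat U^+$, extended by $0$ to $\{r=0\}$. With $s=z/r$ we have
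\[
\widehat U_r=h,\qquad\widehat U_z=\phi',\qquad\widehat U_{rr}=s^2\phi''/r\le0,\qquad\mathcal L\widehat U=0 .
\]
So $U$ is a classical solution away from $\{r=z=0\}$. The cones $\{U>0\}$ and $\{U=0\}$ have interior points and are symmetric under $x\mapsto-x$. Hence no test function with non-zero gradient can be used at a point of $\{r=z=0\}$, and $U$ is a viscosity solution.

\smallskip
{\bf Step 2: barriers on both sides.} For a small $\eta>0$ define
\[
V_\pm(r,z)=W_\pm(\rho,z),\qquad W_\pm(\rho,z)=\widehat U(\rho,z)\pm\frac\eta\rho,\qquad\rho=\sqrt{r^2\pm1}.
\]
The function $V_+$ is smooth in $\R^n$. The function $V_-$ is defined for $r>1$ and is negative for $r$ near $1$, and we extend $(V_-)^+$ by zero. Now write $s=z/\rho$ and $\tau=\eta/\rho^2$. On $\{V_\pm\ge0\}=\{\phi(s)\ge\mp\tau\}$, the quantities $s$ and $\tau$ are bounded. Also $\partial_\rho W_\pm=h\mp\tau\ge h_0/2$ there, if $\eta$ is small.

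On $\{V_\pm=0\}$ we have $|\phi(s)|=\tau$, and so $h^2+\phi'^2=1+O(\tau)$. Since $r^2/\rho^2=1\mp\rho^{-2}$,
\[
|\nabla V_\pm|^2=1\mp\rho^{-2}(\partial_\rho W_\pm)^2+O(\eta\rho^{-2}).
\]
Fix $\eta\le h_0/3$ so small that $|\nabla V_+|<1$ on $\{V_+=0\}$ and $|\nabla V_-|>1$ on $\{V_-=0\}$. Note also that $\partial_zV_+=\phi'\ne0$ on $\{V_+=0\}$.

Next, dropping the subscripts $\pm$, we compute
\[
\frac{V_r}r=\frac{W_\rho}\rho,\qquad V_{rr}=W_{\rho\rho}\pm\rho^{-2}\Big(\frac{W_\rho}\rho-W_{\rho\rho}\Big).
\]
On $\{V_\pm\ge0\}$, both $W_\rho$ and $\rho W_{\rho\rho}=s^2\phi''\pm2\tau$ are bounded. Hence, on that set,
\[
\mathcal LV_\pm=\mp(1-2\mu)\eta\rho^{-3}+O(\mu\rho^{-3}).
\]
For $V_+$ we also have $V_{rr}-V_r/r=r^2\rho^{-3}(s^2\phi''-h+3\tau)\le0$. Now fix $\mu\ll\eta$. By \eqref{L},
\[
F(D^2V_+)<0\ \text{ on }\{V_+\ge0\},\qquad F(D^2V_-)>0\ \text{ on }\{V_-\ge0\}.
\]

{\bf Step 3: sliding.} Let $V_\pm^t(x)=tV_\pm(x/t)$. Since $\widehat U_r>0$, we have $(V_+^t)^+\ge U$ everywhere and $V_-^t<U$ on $\{V_-^t\ge0\}$. Moreover, $(V^t_\pm)^+\to U$ pointwise as $t\to0$.

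Let $D$ be bounded and open, and let $v\in C(\overline D)$ be a supersolution with $v\ge U$ on $\partial D$. For large $t$, $(V_-^t)^+$ vanishes on $\overline D$. Suppose that the inequality $(V_-^t)^+\le v$ fails for some $t>0$. Decreasing $t$ from infinity, we find a first contact at a point of $\overline D\cap\{V_-^t\ge0\}$. It cannot lie on $\partial D$, and Step 2 excludes interior points. Hence $v\ge U$, and $U$ is a least supersolution.

Finally, let $\mathcal A$ consist of all supersolutions in $C(\overline B_1)$ which satisfy (C2) and lie above $U$ on $\partial B_1$. This family satisfies (C1), and its members lie above $U$. It contains every $(V^t_+)^+$, and these functions are also admissible in the sense of \cite{Caf,CVe}. So $U=\inf\mathcal A$.
\end{proof}

\section{Generic partial regularity}\label{S8}

We return to arbitrary $n\ge2$.

\begin{lemma}[{\bf Porosity}]\label{lem:por}
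There is a universal $\eta>0$ with the following property. Let $\mathcal U$ be a totally ordered family of Perron solutions in $B_r(x_0)$, $r\le1$, of problems with the same universal constants. Then there is a ball $B_{\eta r}(y)\subset B_r(x_0)$ such that, for every $u\in\mathcal U$ and every $x\in\FB(u)\cap B_{\eta r}(y)$, the function $u$ is flat in $B_\rho(x)$ for some $\rho\ge\eta r$.
\end{lemma}

\begin{proof}
Take counterexamples with $\eta_k\to0$, and rescale them about $x_0$ by the factor $\sqrt{\eta_k}\,r$. Let $y\in\mathbb Q^n$. For large $k$, some rescaled member has a free boundary point in $B_{\sqrt{\eta_k}}(y)$ at which it is flat at no scale $\rho\ge\sqrt{\eta_k}$.

A diagonal argument gives a totally ordered family of limits $w^y$, $y\in\mathbb Q^n$. Each $w^y(y+\cdot)$ is a blow-up limit, with some constant $Q^y$, and
\begin{equation}\label{N}
\|(w^y)_{y,\rho}-Q^y(x\cdot\nu)^+\|_{L^\infty(B_2)}\ge\varepsilon_1\quad\text{for all }\rho>0\text{ and }|\nu|=1 .
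\end{equation}

Take a fine finite net of rational points in $B_2$, and let $w$ be the smallest of the corresponding functions $w^y$. It vanishes on the whole net. By the Lipschitz bound and Lemma \ref{lem:blow}(ii), it vanishes in $B_{1/2}$. Since $w\not\equiv0$, we can enlarge this ball until it touches $\FB(w)$ at a point $y_0$. Every blow-up of $w$ at $y_0$ vanishes in a half-space. By Lemma \ref{lem:half}, after a rotation there are $\rho_i\to0$ and $\theta>0$ with $w_{y_0,\rho_i}\to\theta x_n^+$.

Choose rational points $y_i$ with $w(y_i)>0$ and $|y_i-y_0|\le\rho_i/i$. Since $w^{y_i}(y_i)=0$, the total order forces $w^{y_i}\le w$. Hence a subsequence of $(w^{y_i})_{y_i,\rho_i}$ converges to a blow-up limit lying below $\theta x_n^+$. This limit satisfies \eqref{N} at the origin, which contradicts Lemma \ref{lem:half}.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{T4}}]
It suffices to consider $t$ in a compact interval $J$. Constants may now depend on $\Omega$, $g$, $J$ and the Lipschitz norms in (b), but $M$ and $\varepsilon$ will be universal. By \eqref{bdry}, all the sets $\FB(u_t)$ lie in one compact set $K\subset\Omega$.

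\smallskip
{\bf Step 1: separation.} We claim that, for some $c>0$ and all $t<s$ in $J$,
\begin{equation}\label{sep}
u_t\le u_s\qquad\text{and}\qquad\dist(\FB(u_t),\FB(u_s))\ge c(s-t).
\end{equation}
Let $|h|\le c(s-t)$, $D=\Omega\cap(\Omega-h)$ and $v=u_s(\cdot+h)$. By \eqref{bdry}, $v\ge u_t$ on $\partial D$ if $c$ is small.

Moreover, $v$ is a supersolution in $D$ for the data $f_t,Q_t$. This is clear in case (a). In case (b) we have $Q(x+h)-s\le Q(x)-t$. The gradients $\xi$ of test functions are bounded, by Proposition \ref{prop:exist}. So (A3) gives $\mathcal H(x,\xi)=(1+O(|h|))\mathcal H(x+h,\xi)$, and hence
\[
\G[v]\le f-s+C|h|\le f-t .
\]

Gluing $v$ to $u_t$ and using the definition of $u_t$, we obtain $u_t(x)\le u_s(x+h)$ in $D$. Thus $u_s$ is positive within distance $c(s-t)$ of $\Omega^+(u_t)$, and \eqref{sep} follows.

\smallskip
{\bf Step 2: counting cubes.} Cover $K$ by finitely many closed cubes in $\Omega$ of side $\rho_0\le1$. Subdivide each cube repeatedly into $M^n$ equal ones, so that generation $k$ has side $\rho_k=\rho_0M^{-k}$. Call a cube of generation $k$ \emph{bad} if it contains a point $x\in\FB(u_t)$, for some $t\in J$, such that $u_t$ is flat in no ball $B_\rho(x)$ with $\rho\ge4\sqrt n\rho_k$.

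The parent of a bad cube is bad. Fix an integer $M\ge8\sqrt n/\eta$. By Lemma \ref{lem:por}, applied in the inscribed ball, every cube has a child which is not bad. Define $\varepsilon$ by $M^{n-\varepsilon}=M^n-1$. Then there are at most $C\rho_k^{-n+\varepsilon}$ bad cubes of generation $k$.

For each such cube $T$, by \eqref{sep}, the values of $t$ with $\FB(u_t)\cap T\neq\emptyset$ lie in an interval $I_T$ of length $C\rho_k$. Put $N_k=\sum_T\mathbf 1_{I_T}$. If $\mathfrak m$ is a measure on $J$ with $\mathfrak m(I)\le C|I|^\sigma$ for all intervals $I$, then
\begin{equation}\label{count}
\int N_k\,d\mathfrak m\le C\rho_k^{-n+\varepsilon+\sigma}.
\end{equation}

{\bf Step 3: conclusion.} The set $\Sing(u_t)$ is covered by $N_k(t)$ cubes of generation $k$. Take $\mathfrak m$ to be Lebesgue measure in \eqref{count}. For almost every $t$ we get $\sum_kN_k(t)\rho_k^{m}<\infty$ for every rational $m>n-1-\varepsilon$. This proves (ii).

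By \eqref{count} and Frostman's lemma, the Borel set of those $t$ for which $\sum_kN_k(t)\rho_k^{n-1}=\infty$ has Hausdorff dimension at most $1-\varepsilon$. Take $t$ outside this set. The points of $\FB(u_t)$ that lie in bad cubes of every generation form an $\Hm$-null set, which contains $\Sing(u_t)$.

Every other point of $\FB(u_t)$ lies in a cube which is not bad, and which either has generation $0$ or has a bad parent. In such a cube $\FB(u_t)$ is contained in a graph with universal Lipschitz constant, by Theorem \ref{thm:flat}. Therefore
\[
\Hm(\FB(u_t))\le C+C\sum_kN_k(t)\rho_k^{n-1}<\infty ,
\]
which proves (i).
\end{proof}

\appendix
\section{Appendix: existence of least supersolutions}

\begin{proposition}\label{prop:exist}
Let $\Omega$ be a bounded $C^2$ domain and $0\le g\in C^2(\overline\Omega)$. Let $\mathcal S$ be the set of supersolutions $v\in C(\overline\Omega)$ with $v\ge g$ on $\partial\Omega$. Then $u=\inf\mathcal S$ belongs to $\mathcal S$ and is a least supersolution. Moreover, $|\nabla u|\le C$ in $\Omega^+(u)$, and
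\begin{equation}\label{bdry}
|u(x)-g(z)|\le C|x-z|\quad\text{for }x\in\overline\Omega,\ z\in\partial\Omega .
\end{equation}
Here $C$ depends only on $\Omega$, $\|g\|_{C^2}$ and universal constants.
\end{proposition}

\begin{proof}
{\bf Step 1: boundary values.} For $z\in\partial\Omega$ take an exterior tangent ball $B_R(y)$ of fixed radius, and let $\psi_z=R^{-\gamma}-|x-y|^{-\gamma}$. Put $N=1+\sup Q$. For large $K$, the functions $g\pm K\psi_z$ have gradient larger than $N$ and satisfy $\G[g+K\psi_z]<f<\G[g-K\psi_z]$. So $g+K\psi_z\in\mathcal S$. No vertical translate of $g-K\psi_z$ can touch a supersolution from below, so this function lies below every member of $\mathcal S$. This gives \eqref{bdry}.

\smallskip
{\bf Step 2: the subsolution inequality.} The function $u$ is upper semicontinuous. Suppose that $\varphi$ touches it from above at $x_0$, with $u(x_0)>0$ and $\G[\varphi](x_0)<f(x_0)$. For small $\rho$, the function $\varphi+|x-x_0|^4-\rho^4/2$ is a positive supersolution in $B_\rho(x_0)$. It exceeds $u$ on $\partial B_\rho(x_0)$, and by compactness it exceeds some member of $\mathcal S$ there. Gluing contradicts the definition of $u(x_0)$. Hence $\G[u]\ge f$ at points where $u>0$.

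\smallskip
{\bf Step 3: continuity.} Consider only test functions with gradient at least $N$. For these, $\Pp(D^2u)\ge-C$, and $\Pm(D^2v)\le C$ for each $v\in\mathcal S$, \emph{throughout} $\Omega$. Indeed, such a test function cannot touch $u$ from above, or $v$ from below, at a zero.

We use the following scaled form of \cite[Theorem 5.1]{IS16}. Let $h\ge0$ be lower semicontinuous in $B_{2r}$, $r\le1$, with $\Pm(D^2h)\le C$ in this sense. If $h\ge m\ge C'r$ on half of the measure of $B_r$, then $h\ge cm$ in $B_r$.

Take $m=\frac12\operatorname{osc}_{B_{2r}}u$. Unless $m<C'r$, this statement applies either to $\sup_{B_{2r}}u-u$, or to $v-\inf_{B_{2r}}u$ for every $v\in\mathcal S$. Therefore
\[
\operatorname{osc}_{B_r}u\le\max\{(1-c/2)\operatorname{osc}_{B_{2r}}u,\ 2C'r\},
\]
and $u$ is continuous. By Dini's theorem it is a uniform limit of members of $\mathcal S$.

\smallskip
{\bf Step 4: conclusion.} By stability, $\G[u]\le f$ in $\Omega^+(u)$. Suppose that $\varphi$ touches $u$ from below at a zero $x_0$, with $|\nabla\varphi(x_0)|>Q(x_0)$. For $\eta$ small and $K$ large, $(1-\eta)\varphi+K\varphi^2-|x-x_0|^4$ touches $u$ strictly from below. Near $x_0$ it is a strict subsolution with gradient larger than $Q$. A vertical translate of it touches a member of $\mathcal S$ from below, which is impossible.

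So $u\in\mathcal S$. Gluing gives \eqref{min}, and Lemma \ref{lem:auto} shows that $u$ is a viscosity solution.

Finally, let $x\in\Omega^+(u)$ and $\rho=\min\{1,\frac12\dist(x,\partial\Omega)\}$. If $d(x)\le\rho$, the gradient bound is Lemma \ref{lem:growth}(i). Otherwise $u$ solves the equation in $B_\rho(x)$, where its oscillation is at most $C\rho$ by \eqref{bdry}. The bound then follows from Theorem \ref{thm:int}.
\end{proof}

\end{document}
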